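# The minimum number of copies of a tight tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a tight $r$-tree with $t$ edges, and let $H$ be an $r$-graph with shadow $\partial H$ and $d=r|H|/|\partial H|\ge t-1$. We prove that $H$ contains at least $(r-1)!\,|\partial H|\,d(d-1)\cdots(d-t+1)$ labelled copies of $T$. This proves the counting conjecture of Mubayi and Verstraëte, which strengthens Kalai's conjecture and was open even for paths in graphs. In fact we prove a stronger bound, attained for every rational $d\ge t-1$, and we determine all hypergraphs that attain it.

## 1. Introduction

Throughout, $r\ge2$, and an $r$-graph is identified with its edge set. A *tight $r$-tree* is an $r$-graph without isolated vertices whose edges can be ordered $e_1,\dots,e_t$ as follows: each $e_i$ with $i\ge2$ has a vertex lying in no earlier edge, and its other $r-1$ vertices lie in one earlier edge, its *parent*. Such a tree has $t+r-1$ vertices. It is a *star* if all its edges contain a common $(r-1)$-set.

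The *shadow* $\partial H$ is the family of $(r-1)$-sets contained in edges of $H$. For $Z\in\partial H$ put
$$N(Z)=\{v: Z+v\in H\},\qquad N[Z]=Z\cup N(Z),\qquad \deg Z=|N(Z)|.$$
By the *degrees* of $H$ we always mean these numbers. Their average is $d(H)=r|H|/|\partial H|$. Let $\operatorname{inj}(T,H)$ be the number of *embeddings* of $T$ in $H$, that is, of injections $V(T)\to V(H)$ taking edges to edges. Write $(x)_t=x(x-1)\cdots(x-t+1)$.

### Previous results

Kalai conjectured that an $n$-vertex $r$-graph with more than $\frac{t-1}{r}\binom n{r-1}$ edges contains every tight $r$-tree with $t$ edges. The case $r=2$ is the Erdős–Sós conjecture. Frankl and Füredi [2] proved Kalai's conjecture for trees with a trunk of size one. Füredi, Jiang, Kostochka, Mubayi and Verstraëte [4] proved it for $r=3$, $t\ge20$ and a trunk of size two.

In 2026, GPT-6 Astra proved the Erdős–Sós conjecture (see [1]) and then Kalai's conjecture. The latter proof, presented by Mubayi and Verstraëte [7], shows that
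$$d(H)>t-1\quad\Longrightarrow\quad \operatorname{inj}(T,H)>0. \tag{1}$$
The $T$-free $r$-graphs with exactly $\frac{t-1}{r}\binom n{r-1}$ edges were determined by Riordan and Scott [8] for $r=2$, and by Frederickson [3] for all $r$.

Mubayi and Verstraëte proposed the following strengthening of Kalai's conjecture.

**Counting conjecture** ([7, Conjecture 2]). *Let $n\ge r$ and $D\ge t-1\ge0$. If $H$ is an $n$-vertex $r$-graph with at least $\frac Dr\binom n{r-1}$ edges, then every tight $r$-tree $T$ with $t$ edges satisfies $\operatorname{inj}(T,H)\ge(r-1)!\binom n{r-1}(D)_t$.*

For graphs, they had earlier obtained this bound up to a factor $1-O(t^5/D^2)$ [6]. Wilson [9] proved it for graphs with $D\ge Ct^4$, where $C$ is a constant, and found the equality cases for large $D$. The paper [7] reports an unverified machine proof for $D>16r^2t^3$, and notes that the conjecture is open even for paths in graphs.

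### New results

Let $L_t$ be the piecewise linear interpolation of $(x)_t$ between the nonnegative integers:
$$L_t(k+\theta)=(1-\theta)(k)_t+\theta\,(k+1)_t\qquad(k\in\mathbb Z_{\ge0},\ 0\le\theta\le1).$$
The polynomial $(x)_t$ is convex on $[t-1,\infty)$, so $L_t(x)\ge(x)_t$ there. For $t\ge2$ this inequality is strict at non-integers.

**Theorem 1.** *For every tight $r$-tree $T$ with $t\ge1$ edges and every nonempty $r$-graph $H$,*
$$\operatorname{inj}(T,H)\ \ge\ (r-1)!\,|\partial H|\;L_t\big(d(H)\big). \tag{2}$$

Since $L_t(x)\ge t!\,(x-t+1)$, an $r$-graph with $\frac{t-1}r|\partial H|+q$ edges has at least $r!\,t!\,q$ embeddings of $T$. Thus Theorem 1 contains (1), and with it the main theorem of [4].

**Corollary 2.** *The counting conjecture is true. Under its hypotheses,*
$$\operatorname{inj}(T,H)\ \ge\ (r-1)!\binom n{r-1}L_t(D)\ \ge\ (r-1)!\binom n{r-1}(D)_t. \tag{3}$$

We also determine when equality holds in (2). The *tight components* of $H$ are the classes of the equivalence relation on its edges generated by sharing $r-1$ vertices. For a family $\mathcal R$ of subsets of a set $U$, let $K(U,\mathcal R)$ consist of the $r$-subsets of $U$ that contain no member of $\mathcal R$. Put
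$$\omega(T)=\max\{|e\cup f|:e,f\in T\}.$$
Call $\mathcal R$ *$T$-separated* if its members have sizes between $2$ and $r$, and $|R\cup R'|>\omega(T)$ for all distinct $R,R'\in\mathcal R$. The empty family is allowed.

**Theorem 3.** *Let $t\ge2$, $d=d(H)\ge t-1$ and $k=\lfloor d\rfloor$.*

1. *If $T$ is a star, equality holds in (2) if and only if every degree of $H$ is $k$ or $k+1$.*
2. *If $T$ is not a star, equality holds in (2) if and only if every tight component of $H$ is either a complete $r$-graph on $k+r-1$ vertices, or is $K(U,\mathcal R)$ with $|U|=k+r$ and $\mathcal R$ $T$-separated. If $d$ is an integer, only components of the first kind occur.*

For graphs, the components in part 2 are $K_{k+1}$, $K_{k+2}$, and $K_{k+2}$ minus an edge. For every $r$, disjoint unions of complete $r$-graphs of orders $k+r-1$ and $k+r$ attain (2) at any prescribed rational $d\ge t-1\ge1$. The case $d=t-1$ recovers the characterizations from [3, 8] mentioned above.

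The method also applies to digraphs, which here have no loops or repeated arcs but may have 2-cycles. An oriented tree is *antidirected* if every vertex is a source or a sink.

**Theorem 4.** *A digraph with $n$ vertices and $dn$ arcs has at least $nL_t(d)$ embeddings of every antidirected tree with $t\ge1$ arcs.*

The existence of one embedding when $d>t-1$ was proved in 2026 by Riordan and Scott, by Santos, Stein and Williams, and by GPT-6 Astra (see [3, 8]).

### Method and credit

We use three devices from GPT-6 Astra's proof of (1), as presented in [7]: permutations with a marked position, reordering of the root edge, and an injection that exchanges two blocks of a permutation.

The new idea is to run many embedding procedures. At each of the $t-1$ gluing steps, the proof of (1) takes the first opportunity. We take the $g_i$-th opportunity at step $i$, for an arbitrary vector $g$ of positive integers. This procedure fails on a proportion at most $\sum g_i/d$ of the marked permutations. Different vectors produce different embeddings, so we can sum over $g$. All the embeddings produced list the vertices of $T$ in one prescribed order, which gains a further factor $t!$.

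The proofs of Theorems 1, 3 and 4 and of Corollary 2 are self-contained.

## 2. Preliminaries

Let $\mathbb N=\{1,2,\dots\}$ and $x_+=\max(x,0)$. For $g\in\mathbb N^{t-1}$, let $|g|$ be the sum of its entries. The set $\mathbb N^0$ consists of the empty vector, whose sum is $0$. For real $x\ge0$,
$$L_t(x)=t!\sum_{g\in\mathbb N^{t-1}}(x-|g|)_+. \tag{4}$$
Indeed, for integer $x$ the sum counts the vectors in $\mathbb N^t$ with sum at most $x$, and there are $\binom xt$ of these. Both sides are linear between consecutive integers.

For a tight tree $T$, fix a defining order and a choice of parents. The *skeleton* $P$ is the graph tree whose nodes are the edges of $T$, each joined to its parent. Adjacent nodes share exactly $r-1$ vertices.

**Lemma 5.**

(a) *The nodes containing a given vertex of $T$ form a subtree of $P$.*

(b) *If $Q$ is a subtree of $P$ and $e\notin Q$ is adjacent to $f\in Q$, then the vertex of $e\setminus f$ lies in no member of $Q$. Hence every subtree of $P$ is a tight tree.*

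(c) *Deleting an edge $ef$ of $P$ splits $T$ into two tight trees whose vertex sets intersect exactly in $e\cap f$.*

*Proof.* Every node containing $v$, except the earliest, has a parent containing $v$. This gives (a). In (b), the path from $e$ to any member of $Q$ passes through $f$. In (c), every path between the two parts passes through $e$ and $f$. So both statements follow from (a). ∎

## 3. The lower bound

Fix a nonempty $r$-graph $H$ on $n$ vertices, and put $d=d(H)$ and $m=n-r+1$. A *word* is a sequence of distinct vertices of $H$, and juxtaposition denotes concatenation. Below, $a=(a_1,\dots,a_{r-1})$ always denotes an ordering of a member of $\partial H$, and $N(a)$ is the neighbourhood of that member.

- A *frame* is a pair $(a;W)$, where $W$ is an ordering of the $m$ vertices outside $a$.
- A *segment* is a pair $(a;X)$, where $X$ is a nonempty word disjoint from $a$ whose last letter lies in $N(a)$.
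- A *state* is a triple $(a;X;Y)$ such that $(a;X)$ is a segment and $(a;XY)$ is a frame. The word $Y$ may be empty.

The number of frames is
$$M=(r-1)!\,|\partial H|\,m!.$$
A frame $(a;W)$ gives $|N(a)|$ states, so there are exactly $dM$ states.

A *layout* of a tight tree $T$ with $t$ edges is an ordering $(x_1,\dots,x_{r-1};y_1,\dots,y_t)$ of $V(T)$ in which $\{x_1,\dots,x_{r-1},y_t\}$ is an edge. The ordered edge $(x_1,\dots,x_{r-1},y_t)$ is the *root* of the layout. Given a layout, an *occurrence* of $T$ in a segment $(a;X)$ is an embedding $\varphi$ of $T$ such that:

- $\varphi(x_i)=a_i$ for all $i$;
- $\varphi(y_1),\dots,\varphi(y_t)$ appear in $X$ in this order;
- $\varphi(y_t)$ is the last letter of $X$.

**Definition.** A *scheme* for a layout specifies, for each $g\in\mathbb N^{t-1}$, a set of segments called *$g$-good*, together with an occurrence $\varphi_{g,\sigma}$ of $T$ in each $g$-good segment $\sigma$. A state $(a;X;Y)$ is called $g$-good if $(a;X)$ is. We require three properties.

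- **(S1)** If $\sigma$ is both $g$-good and $g'$-good, and $\varphi_{g,\sigma}=\varphi_{g',\sigma}$, then $g=g'$.
- **(S2)** At most $|g|M$ states are not $g$-good.
- **(S3)** If $X$ has exactly $t$ letters and $T$ has an occurrence in $(a;X)$, then $(a;X)$ is $(1,\dots,1)$-good.

Property (S3) is needed only for Theorem 3. When $a$ is understood, we call a word $X$ $g$-good if $(a;X)$ is a $g$-good segment. Note that the goodness of a state does not depend on $Y$.

**Lemma 6 (gluing).** *Let $T=T_1\cup T_2$, where $T,T_1,T_2$ are tight trees and $V(T_1)\cap V(T_2)=\{x_1,\dots,x_{r-1}\}$. Write $x=(x_1,\dots,x_{r-1})$. Suppose that $T_1$ and $T_2$ have layouts $(x;y_1,\dots,y_{t_1})$ and $(x;z_1,\dots,z_{t_2})$ with schemes. Then the layout $(x;y_1,\dots,y_{t_1},z_1,\dots,z_{t_2})$ of $T$ has a scheme.*

*Proof.* Write $g\in\mathbb N^{t_1+t_2-1}$ as $g=(p,j,q)$, with $p\in\mathbb N^{t_1-1}$, $j\in\mathbb N$ and $q\in\mathbb N^{t_2-1}$. Below, "$p$-good" refers to the scheme for $T_1$, and "$q$-good" to the scheme for $T_2$.

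Given $a,p,j$, call a word $A$ a *head* if $A$ is $p$-good and has exactly $j$ $p$-good prefixes, counting $A$ itself. This property depends only on $a,p,j$ and $A$. Every word has at most one prefix that is a head.

Declare a segment $\sigma=(a;X)$ to be $g$-good if $X=AB$, where $A$ is a head and $B$ is $q$-good. In that case put
$$\varphi_{g,\sigma}=\varphi_{p,(a;A)}\cup\varphi_{q,(a;B)}.$$
Both maps send $x$ to $a$, and their other values lie in the disjoint words $A$ and $B$. Hence their union is an occurrence of $T$ in $\sigma$.

*Proof of (S1).* We recover $g$ from $\sigma$ and $\varphi=\varphi_{g,\sigma}$. The word $A$ is the prefix of $X$ ending at $\varphi(y_{t_1})$, and $B$ is the rest of $X$. By (S1) for $T_1$ and $T_2$, the restrictions of $\varphi$ determine $p$ and $q$. Finally, $j$ is the number of $p$-good prefixes of $A$.

*Proof of (S2).* Every state $(a;X;Y)$ that is not $g$-good belongs to one of three classes.

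1. *No proper prefix of $X$ is a head, and $X$ is not $p$-good.* There are at most $|p|M$ such states, by (S2) for $T_1$.

2. *No proper prefix of $X$ is a head, and $X$ is $p$-good.* Then $X$ is one of the first $j$ $p$-good prefixes of $XY$. Each frame gives at most $j$ such states, so there are at most $jM$.

3. *$X=AB$, where $A$ is a head and $B$ is nonempty.* Then $(a;B)$ is a segment that is not $q$-good. Consider the map
$$(a;AB;Y)\longmapsto(a;B;AY).$$
Its values are states that are not $q$-good. It is injective, because $A$ is the unique prefix of $AY$ that is a head. So this class has at most $|q|M$ states, by (S2) for $T_2$.

The total is at most $(|p|+j+|q|)M=|g|M$.

*Proof of (S3).* Let $g=(1,\dots,1)$. Suppose that $X$ has $t_1+t_2$ letters and $T$ has an occurrence in $(a;X)$. Write $X=AB$, where $A$ has $t_1$ letters. The occurrence restricts to occurrences of $T_1$ in $(a;A)$ and of $T_2$ in $(a;B)$. So $A$ is $p$-good and $B$ is $q$-good. Every proper prefix of $A$ is too short to be $p$-good, so $A$ is a head. ∎

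**Lemma 7.** *Every ordering of every edge $e$ of a tight tree $T$ is the root of a layout that has a scheme.*

*Proof.* We use induction on $t$. For $t=1$, declare every segment good, with its unique occurrence.

Let $t\ge2$. We first show that it suffices to treat one ordering of $e$. A segment has the form $(a_1,\dots,a_{r-1};I\,a_r)$, where $(a_1,\dots,a_r)$ is an arbitrary ordered edge of $H$ and $I$ is an arbitrary, possibly empty, word disjoint from it. Apply one fixed permutation of $r$ positions both to $(a_1,\dots,a_r)$ and to the root of the layout. Leave $I$, the final word $Y$ of a state, and $y_1,\dots,y_{t-1}$ unchanged. This gives bijections on segments and on states that preserve lengths and occurrences. It therefore carries a scheme to a scheme.

Now let $f$ be a neighbour of $e$ in the skeleton. Lemma 5(c) splits $T$ into tight trees $T_1\ni f$ and $T_2\ni e$ whose vertex sets meet in $e\cap f$. Let $x$ be an ordering of $e\cap f$. By induction, $T_1$ and $T_2$ have layouts with schemes, both beginning with $x$, whose roots are orderings of $f$ and $e$ respectively. Lemma 6 gives a layout of $T$ with a scheme, and its root is an ordering of $e$. ∎

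**Proof of Theorem 1.** Take any layout of $T$ with a scheme, and let $G_g$ be the number of $g$-good states. We count the pairs consisting of a state $(a;X;Y)$ and an occurrence of $T$ in $(a;X)$.

Each embedding $\varphi$ lies in exactly $m!/t!$ pairs. Indeed, $a$ is determined by $\varphi$. The word $XY$ can be any ordering of the other $m$ vertices in which $\varphi(y_1),\dots,\varphi(y_t)$ appear in order, and $X$ must be its prefix ending at $\varphi(y_t)$.

By (S1), there are at least $\sum_gG_g$ pairs. By (S2), $G_g\ge(d-|g|)_+M$. Hence, by (4),
$$\frac{m!}{t!}\operatorname{inj}(T,H)\ \ge\ \sum_gG_g\ \ge\ M\sum_g(d-|g|)_+\ =\ \frac{M}{t!}L_t(d). \tag{5}$$
Since $M=(r-1)!\,|\partial H|\,m!$, this is (2). ∎

**Proof of Corollary 2.** We may assume $D>0$. Since $|\partial H|\le\binom n{r-1}$, we have $d\ge D$. By (4), $L_t(x)/x$ is nondecreasing for $x>0$. So (2) gives
$$\operatorname{inj}(T,H)\ \ge\ r!\,|H|\,\frac{L_t(d)}d\ \ge\ r!\,|H|\,\frac{L_t(D)}D\ \ge\ (r-1)!\binom n{r-1}L_t(D). \tag{6}$$
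Finally, $L_t(D)\ge(D)_t$. ∎

**Proof of Theorem 4.** Take $r=2$, and let the frames be all $M=n!$ orderings $(a;W)$ of the vertices. There are now two types of segment $(a;X)$. In type $+$ the last letter of $X$ is an out-neighbour of $a$, and in type $-$ it is an in-neighbour. There are $dM$ states of each type.

A layout has type $+$ if $x_1$ is a source, and type $-$ if $x_1$ is a sink. Define occurrences and schemes as before, using only segments and states of the layout's type.

In Lemma 6 all three layouts have the same type, because $T$ is antidirected, so that proof is unchanged. In Lemma 7, reversing the root changes the type of the layout. Exchanging $a$ with the last letter of $X$ is correspondingly a bijection between the segments of the two types, and between their states. So Lemma 7 holds as well. Now (5), with $m=n-1$ and $M=n!$, gives the result. ∎

## 4. The cases of equality

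In this section $t\ge2$ and $k\ge t-1$. Call an $r$-graph *extremal* if it attains equality in (2).

Distinct tight components have disjoint shadows, and each copy of $T$ lies in one tight component. So $|H|$, $|\partial H|$ and $\operatorname{inj}(T,H)$ are additive over tight components. Since $L_t$ is linear on $[k,k+1]$, Theorem 1 applied to each component gives the following.

**Observation 8.** *If all degrees of $H$ lie in $\{k,k+1\}$, then $H$ is extremal if and only if each of its tight components is extremal.*

### 4.1 Local consequences of equality

Let $e$ be a leaf of the skeleton of $T$, with neighbour $f$. Put $F=e\cap f$, and let $S$ be the tight tree formed by the other $t-1$ edges.

**Lemma 9.** *Suppose that $H$ is extremal and $\lfloor d(H)\rfloor=k$. Let $Z\in\partial H$.*

(a) *$\deg Z\in\{k,k+1\}$.*

(b) *If $\deg Z=k$, then every injection $V(S)\to N[Z]$ that maps $F$ onto $Z$ is an embedding of $S$.*

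(c) *If $\deg Z=k+1$, then every embedding of $S$ that maps $F$ onto $Z$ has its image in $N[Z]$.*

*Proof.* Construct a scheme for $T$ by Lemma 6, with $T_1=S$ rooted at $f$, $T_2=\{e\}$, and $x$ an ordering of $F$. Equality in (5) forces $G_g=(d-|g|)_+M$ for every $g$.

Let $p=(1,\dots,1)\in\mathbb N^{t-2}$. For a frame $(a;W)$, let $\xi$ be the number of prefixes of $W$ that are $p$-good for $S$. Let $\eta_j$ be the number that are $(p,j)$-good for $T$. By construction, $\eta_j$ counts the letters of $N(a)$ after the $j$-th $p$-good prefix, and $\eta_j=0$ if $\xi<j$.

Put $\mu=d-t+2$ and $h=\lfloor\mu\rfloor=k-t+2\ge1$. With expectations taken over a uniformly random frame, we have
$$\eta_j\ge(\xi-j)_+,\qquad \mathbb E\,\eta_j=(\mu-j)_+,\qquad \mathbb E\,\xi\ge\mu,$$
where the last inequality is (S2) for $S$.

For $1\le j\le h$ we get $\mathbb E\,\eta_j\le\mathbb E(\xi-j)$, so $\eta_j=\xi-j$ in every frame. Taking $j=h$ gives $\xi\ge h$. Also $\mathbb E\,\eta_{h+1}=0$, so $\xi\le h+1$. Thus, in every frame,
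$$\xi\ge h\qquad\text{and}\qquad\eta_1=\xi-1\le h. \tag{7}$$

As in the equality argument of [8], take a frame in which $a$ orders $Z$ and $W$ begins with $N(Z)$. Every $p$-good prefix then has length between $t-1$ and $\deg Z$. Hence $\deg Z-t+2\ge\xi\ge h$, that is, $\deg Z\ge k$. If $\deg Z=k$, the prefix of length $t-1$ must be $p$-good. So mapping the layout of $S$, in order, to $a$ followed by this prefix gives an embedding. The orders of $Z$ and $N(Z)$ were arbitrary, which proves (b).

Next let $\psi$ be any embedding of $S$ with $\psi(F)=Z$. At least one exists, since $\xi\ge1$ in every frame. Take a frame that begins with the $\psi$-image of the layout of $S$. By (S3), its first $p$-good prefix has length $t-1$. So (7) gives
$$|N(Z)\setminus\psi(V(S))|=\eta_1\le k-t+2.$$
The image of $\psi$ has exactly $t-1$ vertices outside $Z$. Therefore $\deg Z\le k+1$, and equality forces all these vertices into $N(Z)$. This proves (a) and (c). ∎

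**Lemma 10.** *Suppose in addition that $T$ is not a star. If $Z,Z'$ are $(r-1)$-subsets of a common edge of $H$ and $\deg Z\le\deg Z'$, then $N[Z]\subseteq N[Z']$.*

*Proof.* Some edge of $S$ contains $F$, and some edge of $S$ does not. So $S$ has two edges, adjacent in the skeleton, of the form
$$f_1=F+y,\qquad f_2=F-x+y+z,$$
where $x\in F$ and $z\notin f_1$.

We may assume $Z\ne Z'$. Write $Z=J+u$ and $Z'=J+u'$. It suffices to show that each $v\in N(Z)\setminus\{u'\}$ lies in $N(Z')$.

Suppose that $\deg Z=k$. Map $F$ onto $Z$ with $x\mapsto u$, and let $y\mapsto u'$ and $z\mapsto v$. Since $k\ge t-1$, this extends to an injection $V(S)\to N[Z]$. By Lemma 9(b), the image $Z'+v$ of $f_2$ is an edge.

Otherwise $\deg Z'=k+1$. Map $F$ onto $Z'$ with $x\mapsto u'$, and let $y\mapsto u$ and $z\mapsto v$. This embeds $\{f_1,f_2\}$. Using Lemma 5(b), extend it to $S$ one edge at a time. This is possible: when $i\le t-2$ edges have been embedded, the attaching $(r-1)$-set has at least $t-1$ neighbours, of which at most $i$ are used. Lemma 9(c) now gives $v\in N(Z')$. ∎

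**Lemma 11.** *Under the hypotheses of Lemma 10, let $C$ be a tight component of $H$. If all degrees of $C$ equal $k$, then $C$ is complete on $k+r-1$ vertices. Otherwise $C$ spans exactly $k+r$ vertices.*

*Proof.* In the first case, Lemma 10 shows that $N[Z]$ is the same set $U$ for all $Z\in\partial C$. It has $k+r-1$ elements and contains every edge of $C$. Replacing a vertex of an edge by any vertex of $U$ outside that edge gives another edge. So $C$ is complete on $U$.

In the second case, let $U=N[Z_0]$ for some $Z_0\in\partial C$ of degree $k+1$, so that $|U|=k+r$. Call an edge *anchored* if it contains an $(r-1)$-set $Z$ with $N[Z]=U$. Anchored edges lie in $U$, and they cover $U$. So it suffices to show that an edge $E'$ sharing $r-1$ vertices with an anchored edge $E$ is anchored.

Take $Z\subset E$ with $N[Z]=U$. We may assume $Z\not\subset E'$, and write
$$Z=J+x,\qquad E=J+x+v,\qquad E'=J+v+y.$$
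For each $u\in U\setminus Z$, the sets $Z$ and $J+u$ lie in the edge $Z+u$. Since $Z$ has maximum degree, Lemma 10 gives
$$N[J+u]\subseteq U\qquad\text{for all }u\in U\setminus Z. \tag{8}$$
Taking $u=v$ shows that $y\in U$, so (8) also applies to $u=y$. Hence $E'$ is anchored if $J+v$ or $J+y$ has degree $k+1$.

Suppose that both have degree $k$. By Lemma 10, $N[J+v]=N[J+y]=U-u$ for some $u\in U$. This set contains $E\cup E'$, so $u\notin E\cup E'$. Neither $J+u+v$ nor $J+u+y$ is an edge. By (8), $N[J+u]\subseteq U-v-y$. Thus $J+u\in\partial H$ has degree at most $k-1$, contrary to Lemma 9(a). ∎

### 4.2 Hypergraphs on $k+r$ vertices

**Lemma 12.** *Let $C$ be an $r$-graph on a set $U$ of size $k+r$. The following are equivalent.*

(i) *$C$ covers $U$, has all degrees in $\{k,k+1\}$, and is extremal.*

(ii) *$C=K(U,\mathcal R)$ for a $T$-separated family $\mathcal R$.*

*Proof.* We first derive a criterion for extremality, valid when $C$ is nonempty and has all degrees in $\{k,k+1\}$. Put
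$$\alpha=|C|\Big/\binom{k+r}r,\qquad \beta=|\partial C|\Big/\binom{k+r}{r-1}.$$
Then $d(C)=(k+1)\alpha/\beta$. On $[k,k+1]$ we have $L_t(x)=(k+1)_t\big(1-t+\frac{tx}{k+1}\big)$. So the right side of (2) for $C$ equals
$$(k+r)_{t+r-1}\,\big(t\alpha-(t-1)\beta\big). \tag{9}$$

For an injection $\varphi:V(T)\to U$, define a subforest $P_\varphi$ of the skeleton $P$. Its nodes are the $e\in T$ with $\varphi(e)\notin C$. Its edges are the edges $ee'$ of $P$ with $\varphi(e\cap e')\notin\partial C$; both ends of such an edge are nodes of $P_\varphi$. Let $c(\varphi)$ be the number of components of $P_\varphi$. Then $\varphi$ is an embedding exactly when $c(\varphi)=0$.

The number of components of a forest is its number of nodes minus its number of edges. So for a uniformly random injection $\varphi$,
$$\mathbb E(1-c)=1-t(1-\alpha)+(t-1)(1-\beta)=t\alpha-(t-1)\beta.$$
There are $(k+r)_{t+r-1}$ injections. By (9), $C$ is extremal exactly when $\Pr(c=0)=\mathbb E(1-c)$. Hence
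$$C\text{ is extremal}\iff c(\varphi)\le1\text{ for every injection }\varphi. \tag{10}$$

*(ii) implies (i).* Since $\omega(T)\ge r+1$, an $(r+1)$-set contains at most one member of $\mathcal R$. So an $(r-1)$-subset of $U$ containing no member of $\mathcal R$ lies in at most one non-edge. These sets therefore form $\partial C$, and all degrees are $k$ or $k+1$. Also $C$ covers $U$. Indeed, any $(r+1)$-set containing a given vertex $v$ contains at most one member of $\mathcal R$, of size at least two, so deleting a suitable vertex other than $v$ leaves an edge.

Fix $\varphi$ with $P_\varphi$ nonempty. By separation, exactly one $R\in\mathcal R$ is contained in the image of an edge of $T$. The nodes of $P_\varphi$ are those containing $\varphi^{-1}(R)$. By Lemma 5(a), they form a subtree of $P$, and every edge of this subtree belongs to $P_\varphi$. So $c(\varphi)=1$, and $C$ is extremal by (10).

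*(i) implies (ii).* Let $\mathcal R$ consist of the minimal subsets of $U$ of size at most $r$ that lie in no edge of $C$. Then $C=K(U,\mathcal R)$. Since $C$ covers $U$, all members of $\mathcal R$ have size at least two.

We claim that no $r$-set contains two members of $\mathcal R$. Otherwise choose distinct $R,R'\in\mathcal R$ with $|R\cup R'|$ minimum, so that $|R\cup R'|\le r$. Pick $x\in R\setminus R'$ and $x'\in R'\setminus R$, and let $I=(R\cup R')-x-x'$. A member $R''\subseteq I$ of $\mathcal R$ would have $|R\cup R''|<|R\cup R'|$, so there is none. Hence $I\subseteq Z$ for some $Z\in\partial C$. Since $R\subseteq Z+x$ and $R'\subseteq Z+x'$, neither $x$ nor $x'$ lies in $N[Z]$. So $\deg Z\le k-1$, a contradiction.

Thus, for each node $e$ of a forest $P_\varphi$, the set $\varphi(e)$ contains exactly one member of $\mathcal R$. For each edge $ee'$ of $P_\varphi$, the set $\varphi(e\cap e')$ also contains a member. So the member is constant on each component of $P_\varphi$.

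Suppose that distinct $R,R'\in\mathcal R$ satisfy $s:=|R\cup R'|\le\omega(T)$. By the claim, $s>r$. Enlarge $R$ and $R'$ to $r$-sets $A$ and $A'$ inside $R\cup R'$, so that $|A\cup A'|=s$. As $e'$ moves along a path in $P$ starting at $e$, the number $|e\cup e'|$ starts at $r$ and changes by at most one at each step. So $T$ has edges $e,e'$ with $|e\cup e'|=s$.

Since $|U|\ge|V(T)|$, there is an injection $\varphi$ with $\varphi(e)=A$ and $\varphi(e')=A'$. Then $e$ and $e'$ lie in different components of $P_\varphi$, contrary to (10). Hence $\mathcal R$ is $T$-separated. ∎

**Proof of Theorem 3.** If $H$ is extremal, its degrees lie in $\{k,k+1\}$ by Lemma 9(a). If $T$ is a star, then
$$\operatorname{inj}(T,H)=(r-1)!\sum_{Z\in\partial H}(\deg Z)_t.$$
So for stars the degree condition is also sufficient, by the linearity of $L_t$ on $[k,k+1]$.

Let $T$ be a non-star. If $H$ is extremal, then so is each tight component, by Observation 8. Lemmas 11 and 12 show that the components have the stated forms. If $d=k$, all degrees equal $k$, and Lemma 11 leaves only complete $r$-graphs on $k+r-1$ vertices.

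Conversely, the complete $r$-graph on $k+r-1$ vertices has all degrees $k$. It is extremal because
$$(k+r-1)_{t+r-1}=(r-1)!\binom{k+r-1}{r-1}(k)_t.$$
The other listed components are extremal with degrees in $\{k,k+1\}$, by Lemma 12. Observation 8 completes the proof. ∎

## 5. Sharpness for a given number of vertices

A *Steiner system* $S(s,q,n)$ is a family of $q$-subsets of an $n$-set, called blocks, that covers every $s$-subset exactly once.

**Corollary 13.** *Let $t\ge2$ and $D>t-1$. Equality holds in the counting conjecture if and only if $D$ is an integer and one of the following holds:*

- *$T$ is a star, and every $(r-1)$-subset of $V(H)$ lies in exactly $D$ edges;*
- *$H$ is the union of the complete $r$-graphs on the blocks of an $S(r-1,D+r-1,n)$.*

*Proof.* Suppose that equality holds. Then $L_t(D)=(D)_t$, so $D$ is an integer. By (4), $L_t(x)/x$ is positive and strictly increasing for $x>t-1$. So equality in (6) forces $d=D$ and $r|H|=D\binom n{r-1}$. Hence $\partial H$ contains every $(r-1)$-set and $H$ is extremal. Theorem 3 now gives the stated structure. It also gives the converse. ∎

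The first inequality in (3) is also sharp between the integers. Keevash [5] proved that, for fixed $q>s$, an $S(s,q,n)$ exists for all large $n$ such that $\binom{q-i}{s-i}$ divides $\binom{n-i}{s-i}$ for $0\le i<s$. These conditions hold whenever $q!$ divides $n-s+1$.

Given $k\ge t-1\ge1$, we can therefore choose $b$ for which both $S(r-1,k+r-1,b)$ and $S(r-1,k+r,b)$ exist, and then arbitrarily large $n$ for which $S(r-1,b,n)$ exists. In the last system, replace a proportion $\theta$ of the blocks by copies of $S(r-1,k+r,b)$ and the rest by copies of $S(r-1,k+r-1,b)$. Put a complete $r$-graph on each resulting block. This $r$-graph is extremal, has complete shadow and has $d(H)=k+\theta$. So it attains the first inequality in (3) with $D=k+\theta$. As $n$ grows, the available values of $\theta$ become dense in $[0,1]$.
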